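\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Interior gradient estimates]{The Bombieri--De Giorgi--Miranda gradient estimate in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal graphs, interior gradient estimate, Sobolev inequality, Heisenberg group, Riemannian approximation}

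\begin{abstract}
We prove interior gradient estimates for minimal $t$-graphs in the Heisenberg group $\Hn$ and for minimal graphs over $\Hn$, when $n\ge2$. The estimates involve only the height of the graph, require no smallness, and are uniform along the Riemannian metrics $g_\e$ that collapse to the sub-Riemannian one. It follows that every $BV$ local minimizer of the area of $t$-graphs is locally Lipschitz, which is false for $n=1$, and that bounded area-minimizing graphs over $\Hn$ are smooth. The main tool is a Sobolev inequality for the horizontal tangential gradient, valid on every perimeter-minimizing boundary in $\Hn\times\R^k$, $n\ge 2$.
\end{abstract}
\maketitle

\section{Introduction}
Using Miranda's Sobolev inequality on minimal hypersurfaces \cite{Mir}, Bombieri, De Giorgi and Miranda \cite{BDM} bounded the gradient of a solution of the minimal surface equation at an interior point in terms of the height of its graph. This bound makes the equation uniformly elliptic. It gives the smoothness of $BV$ minimizers of the area, whatever their boundary values, and a Liouville theorem for positive solutions.

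In sub-Riemannian geometry, minimal surfaces are usually constructed as limits of minimal surfaces for collapsing Riemannian metrics $g_\e$ (see \cite{Pauls}, \cite{CHY}, \cite{CCM2}). With such applications in mind, Capogna, Citti and Rea \cite{CCR} showed that the doubling, Poincar\'e and Harnack inequalities hold uniformly in $\e$. Their theory applies to equations of mean curvature type only once a gradient bound independent of $\e$ is available. The Riemannian interior estimates do not provide one, because the Ricci curvature of $g_\e$ is unbounded below as $\e\to0$.

This paper contains two results for the Heisenberg groups $\Hn$ with $n\ge2$.

(a) The Bombieri--De Giorgi--Miranda estimate holds, uniformly in $\e$, for $t$-graphs in $\Hn$ and for graphs over $\Hn$. As a consequence we obtain the interior regularity of $BV$ minimizers for both problems.

(b) Miranda's Sobolev inequality holds on every boundary that minimizes the horizontal perimeter. No regularity of the boundary is assumed, and characteristic points are allowed.

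The closest earlier gradient bounds are global. Pauls \cite{Pauls} and Cheng, Hwang and Yang \cite{CHY} obtained Lipschitz minimal $t$-graphs under convexity hypotheses on the domain and regularity hypotheses on the boundary data. Pinamonti, Serra Cassano, Treu and Vittone \cite{PSTV} proved that $BV$ minimizers are Lipschitz under the bounded slope condition. Bounds of the same nature for graphs over step two groups are due to Capogna, Citti and Manfredini \cite{CCM}. Without assumptions at the boundary, Serra Cassano and Vittone \cite{SCV} proved that minimizing $t$-graphs are locally bounded; to our knowledge, not even their continuity was known. For the Riemannian problem with $\e$ fixed see \cite{PV}. Intrinsic graphs lead to a different equation, which we do not consider; see \cite{CCM2}, \cite{Young}.

\subsection{\bf Gradient estimates and regularity of minimizers}
Write the points of $\Hn$ as $x=(z,t)\in\R^{2n}\times\R$. Let $J$ be the matrix whose only non-zero entries are $J_{a,a+n}=-J_{a+n,a}=1$, $1\le a\le n$, and let
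\begin{equation}\label{fields}
T=\p_t,\qquad X_i=\p_{z_i}-\tfrac12(Jz)_iT,\qquad\text{so that}\quad [X_i,X_j]=J_{ij}T .
\end{equation}
The metric $g_\e$ makes the frame $X^\e=(X_1,\dots,X_{2n},\e T)$ orthonormal. We set
$$D_R=\{z:|z|<R\},\qquad |x|=\max(|z|,|t|^{1/2}),\qquad B_R=\{x:|x|<R\}.$$
The $t$-graph $\{t=f(z)\}\subset\Hn$ is minimal for $g_\e$ when
\begin{equation}\label{eqI}
\dv\bigg(\frac{\nabla f+\frac12Jz}{\sqrt{\e^2+|\nabla f+\frac12Jz|^2}}\bigg)=0,
\end{equation}
and the graph in $\Hn\times\R$ of a function $u$ on $\Hn$ is minimal when
\begin{equation}\label{eqII}
\sum_{i=1}^{2n+1}X_i^\e\bigg(\frac{X^\e_iu}{\sqrt{1+|X^\e u|^2}}\bigg)=0 .
\end{equation}
Both classes of surfaces are invariant under left translations, so we state the estimates at the origin.

\begin{thrm}[Gradient estimate for $t$-graphs]\label{T:I}
Let $n\ge2$. There is $C=C(n)$ such that, for $0<\e\le R$, every smooth solution $f$ of \eqref{eqI} in $D_R$ satisfies
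$$|\nabla f(0)|\le CR\exp\Big(C\,\frac{\sup_{D_R}f-f(0)}{R^2}\Big).$$
\end{thrm}

\begin{thrm}[Gradient estimate for graphs over $\Hn$]\label{T:II}
Let $n\ge2$. There is $C=C(n)$ such that, for $0\le\e\le R$, every smooth solution $u$ of \eqref{eqII} in $B_R$ satisfies
$$|X^\e u(0)|\le C\exp\Big(C\,\frac{\sup_{B_R}u-u(0)}{R}\Big).$$
\end{thrm}

Euclidean minimal graphs $u=u(z)$ solve \eqref{eqII}, so the exponential dependence in Theorem \ref{T:II} cannot be improved \cite{Finn}.

For $\e=0$ the two area functionals are
\begin{equation}\label{areas}
\int|Df+\tfrac12Jz|\qquad\text{and}\qquad\int\sqrt{1+|Xu|^2}.
\end{equation}
They are defined, as total variations, whenever $Df$, respectively $Xu=(X_1u,\dots,X_{2n}u)$, is a Radon measure. A {\it local minimizer} is a function whose area cannot be decreased by a compactly supported perturbation in this class.

\begin{thrm}[Interior regularity]\label{T:reg}
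Let $n\ge2$.

(i) A locally bounded local minimizer $f$ of the first functional in \eqref{areas}, in an open set $\Om\subset\R^{2n}$, is locally Lipschitz. If $D_R\subset\Om$, then
\begin{equation}\label{lip}
\|\nabla f\|_{L^\infty(D_{R/4})}\le CR\exp\big(CR^{-2}\osc_{D_R}f\big),\qquad C=C(n).
\end{equation}

(ii) A locally bounded local minimizer $u$ of the second functional, in an open set $\Om\subset\Hn$, is smooth.
\end{thrm}

In (i), local boundedness is automatic by \cite{SCV}.

\begin{cor}[Liouville theorem]\label{C:liou}
Let $n\ge2$ and let $u$ be a smooth solution of \eqref{eqII} with $\e=0$ in all of $\Hn$. If $u(x)\ge-C_0(1+|x|)$ for some $C_0$, then $u$ is an affine function of $z$. In particular, positive entire solutions are constant.
\end{cor}

Some growth condition is needed, since $u=t$ is a solution. The hypothesis $n\ge2$ is necessary in Theorem \ref{T:reg}(i), as one sees from a familiar family of ruled surfaces (cf. \cite{Pauls}, \cite{SCV}). If $n=1$ and $f=\frac12z_1z_2+g(z_1)$ with $g$ non-decreasing, then $Df+\frac12Jz=(z_2+Dg,0)$. Thus $f$ is calibrated in $\{z_2>0\}$ by the constant field $(1,0)$, and it is a minimizer even if $g$ has jumps. We do not know whether Theorem \ref{T:II} holds for $n=1$, and we do not treat the corresponding flows.

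\subsection{\bf The Sobolev inequality on minimal boundaries}
Let $\G_k=\Hn\times\R^k$, where the new directions are horizontal, and let $N=2n+k+2$ be its homogeneous dimension. For a set $E$ of locally finite horizontal perimeter, denote by $\mu$ the perimeter measure, by $\nu$ the horizontal unit normal, and by
$$\delta\phi=X\phi-(X\phi\cdot\nu)\nu$$
the horizontal tangential gradient.

\begin{thrm}[Sobolev inequality]\label{T:sob}
Let $n\ge2$ and $k\ge0$. There are constants $K\ge8$ and $C$, depending only on $n$ and $k$, such that if $E$ minimizes the horizontal perimeter in $B_{Kr}\subset\G_k$, then for every $\phi\in C^1_0(B_r)$
\begin{equation}\label{sob}
\Big(\int|\phi|^{\frac{N-1}{N-2}}d\mu\Big)^{\frac{N-2}{N-1}}\le C\int|\delta\phi|\,d\mu .
\end{equation}
\end{thrm}

This fails on the plane $\{z_1=0\}$ of $\mathbb H^1$, where $|\delta\phi|=|\p_{z_2}\phi|$. Inequalities of Michael--Simon type \cite{MS} on smooth hypersurfaces of Carnot groups were studied by Montefalcone \cite{Mon}. They contain additional terms involving the non-horizontal part of the normal, which is unbounded near characteristic points.

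The proof of Theorem \ref{T:sob} uses no monotonicity formula. When $n\ge2$, the compatibility conditions for a horizontal gradient are of first order, as Rumin \cite{Rumin} observed. We combine a homotopy formula in the spirit of Baldi, Franchi and Pansu \cite{BFP} with the Euclidean device of spanning a cycle by level sets of a circle-valued function \cite{ABL}, \cite{ABO}.

The gradient estimates then follow the integral scheme of \cite{BDM}, \cite{LU}, \cite{Simon}, with a different obstacle in each case. For $t$-graphs, the height is measured in a direction that $\delta$ does not see, and we recover this direction from a commutator identity (Lemma \ref{L:comm}). For graphs over $\Hn$, the derivative $Tu$ enters the differentiated equation and may be much larger than $Xu$. It is controlled through two exact squares in a Bochner formula (Lemmas \ref{L:boch} and \ref{L:cacc}). The idea of weighting $Tu$ with an additional cut-off factor goes back at least to Zhong \cite{Zhong}; compare also \cite{BG}. Uniformity in $\e$ is obtained by adding a variable, in the spirit of \cite{CM}.

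\section{Preliminaries}
From now on $n\ge2$, and $C$ denotes constants depending only on $n$ and $k$. Put $m=2n+k$ and extend $J$ by zeros to an $m\times m$ matrix. Then $\G_k=\R^m\times\R$, with product
$$(z,t)(z',t')=(z+z',\,t+t'+\tfrac12z\cdot Jz')$$
and dilations $\Delta_\lambda(z,t)=(\lambda z,\lambda^2t)$. The left invariant fields $X=(X_1,\dots,X_m)$, the norm $|x|$ and the sets $D_r$, $B_r$ are defined by the same formulas as before. The function $|x^{-1}y|$ is a distance, whose balls $B_r(x)=xB_r$ have Lebesgue measure $|B_1|r^N$.

A set $E$ has locally finite perimeter in an open set $U$ if $X\one_E=\nu\mu$ there, with $\mu$ a Radon measure and $|\nu|=1$. By the coarea formula \cite{FSSC}, $E$ minimizes the perimeter in $U$ if and only if
\begin{equation}\label{min}
\mu(U')\le|Xv|(U')
\end{equation}
whenever $U'\Subset U$ is open, $Xv$ is a measure, and $v-\one_E$ has compact support in $U'$. Taking $v=(1-\zeta)\one_E$ with a cut-off function $\zeta$ gives $\int\zeta\,d\mu\le\int|X\zeta|\,dx$. Hence
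\begin{equation}\label{area}
\mu(B_r(x))\le Cr^{N-1}\qquad\text{if }B_{2r}(x)\subset U .
\end{equation}
Inequality \eqref{min} holds if $\nu$ extends to a smooth unit field $V$ on $U$ with $\sum X_iV_i=0$. This is the case for the following two types of sets.

\smallskip
{\it Type I.} Let $f$ be smooth in $\Om\subset\R^m$, and put $p=\nabla f+\frac12Jz$ and $\rho=|p|$. Assume that
\begin{equation}\label{I}
\rho>0,\qquad\dv(p/\rho)=0.
\end{equation}
The set $E=\{t<f(z)\}\subset\G_k$ has $\nu=p/\rho$ and $d\mu=\rho\,dz$. It minimizes the perimeter in $\Om\times\R$.

\smallskip
{\it Type II.} Let $u$ be smooth in $\Om\subset\G_k$, and put $p=Xu$ and $W=\sqrt{1+|p|^2}$. Assume that
\begin{equation}\label{II}
\textstyle\sum_iX_i(p_i/W)=0.
\end{equation}
The set $E=\{(x,y):y<u(x)\}\subset\G_k\times\R=\G_{k+1}$ has $\nu=(p,-1)/W$ and $d\mu=W\,dx$. It minimizes the perimeter in $\Om\times\R$.

\smallskip
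In both cases $\delta\phi$ depends only on the restriction of $\phi$ to the graph. We identify functions on the graph with functions on $\Om$, and extend the latter to $\Om\times\R$ as constants in the last variable. Theorems \ref{T:I} and \ref{T:II} reduce to the next statement, in which $K$ is the constant of Theorem \ref{T:sob} for the group containing $E$.

\begin{prop}\label{P:main}
(i) If $f$ satisfies \eqref{I} in $D_K$, $f(0)=0$ and $f\le M$, then $\log\rho(0)\le C(1+M)$.

(ii) If $u$ satisfies \eqref{II} in $B_K$, $u(0)=0$ and $u\le M$, then $\log W(0)\le C(1+M)$.
\end{prop}

Indeed, if $f$ solves \eqref{eqI} in $D_R$, then $\tilde f(z,s)=f(z)-f(0)+\e s$ satisfies \eqref{I} in $D_R\subset\R^{2n+1}$, with $p=(\nabla f+\frac12Jz,\e)$. Moreover $\tilde f\le\sup f-f(0)+R^2$. Part (i), applied to $r^{-2}\tilde f(r\,\cdot)$ with $r=R/K$, gives Theorem \ref{T:I}.

Similarly, if $u$ solves \eqref{eqII} in $B_R$, then $\tilde u(z,s,t)=u(z,t+\e s)-u(0)$ satisfies \eqref{II} in $B_{R/2}\subset\G_1$, because $\p_s\tilde u=\e Tu$. Part (ii), applied to $r^{-1}\tilde u\circ\Delta_r$ with $r=R/(2K)$, gives Theorem \ref{T:II}.

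\section{Gradient estimates and regularity}
In this section we use Theorem \ref{T:sob}. Its proof, in Section \ref{S:sob}, is independent of what follows. We start with a form of Moser's iteration in which the function may change at each step. Let $N$ be the homogeneous dimension of the group containing $E$, and set
$$\kappa=\frac{N-1}{N-3},\qquad\beta_j=\kappa^j,\qquad r_j=\tfrac12+2^{-j-1}\qquad(j\ge0).$$
Fix $\eta_j\in C_0^\infty(B_{r_j})$ with $0\le\eta_j\le1$, $\eta_j=1$ on $B_{r_{j+1}}$ and $|X\eta_j|\le C_12^j$, where $C_1\ge1$.

\begin{lemma}\label{L:moser}
Let $E$ minimize the perimeter in $B_K$. Let $\ell_j\ge1$ be smooth functions with $\ell_{j+1}\le\ell_j$ $\mu$-a.e. in $B_{r_{j+1}}$, and suppose that for some $\Lambda\ge1$ and all $j$
\begin{equation}\label{hyp}
\int\eta_j^2\ell_j^{\beta_j}|\delta\ell_j|^2d\mu\le\Lambda^{j+1}\int_{B_{r_j}}\ell_j^{\beta_j}d\mu .
\end{equation}
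Then $\inf_j\ell_j\le C(n,k,\Lambda)\int_{B_1}\ell_0\,d\mu$ at $\mu$-a.e. point of $B_{1/2}$.
\end{lemma}

\begin{proof}
Inequality \eqref{sob} for $|\phi|^{2(N-2)/(N-3)}$ and H\"older's inequality give $\|\phi\|_{L^{2\kappa}(\mu)}\le C\|\delta\phi\|_{L^2(\mu)}$. Apply this to $\phi=\eta_j\ell_j^{\beta_j/2}$ and put $Y_j=\|\ell_j\|_{L^{\beta_j}(B_{r_j},\mu)}$. Since $\ell_j\ge1$, we find
$$Y_{j+1}^{\beta_j}\le C(\beta_j^2\Lambda^{j+1}+4^j)\,Y_j^{\beta_j}.$$
As $\sum(j+1)/\beta_j<\infty$, it follows that $\sup_jY_j\le C(n,k,\Lambda)Y_0$.
\end{proof}

\subsection{Proof of the estimate for $t$-graphs}
We prove Proposition \ref{P:main}(i). The first lemma controls an arbitrary derivative by a product of two tangential ones. For each index $i$, choose $a\le n$ with $i\notin\{a,a+n\}$; this is possible because $n\ge2$. Let $[\xi,\xi',\xi'']_i$ be the determinant formed with the components $a$, $a+n$, $i$ of three vectors.

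\begin{lemma}\label{L:comm}
Let $f,\ell\in C^\infty(\Om)$, $\psi\in C_0^\infty(\Om)$ and $p=\nabla f+\frac12Jz$. Then
\begin{equation}\label{comm}
\int\psi\,\p_i\ell\,dz=\int[\nabla\psi,p,\nabla\ell]_i\,dz .
\end{equation}
In particular, if $p$ does not vanish, $\big|\int\psi\,\p_i\ell\,dz\big|\le\int|\delta\psi||\delta\ell|\,d\mu$.
\end{lemma}

\begin{proof}
On each three-plane where only $z_a,z_{a+n},z_i$ vary, the form $\vartheta=\sum p_jdz_j$ satisfies $d\vartheta=-dz_a\wedge dz_{a+n}$. Integrating $d(\psi\,\vartheta\wedge d\ell)$ over these planes gives \eqref{comm}. The determinant does not change when multiples of $p$ are subtracted from $\nabla\psi$ and $\nabla\ell$. Its absolute value is therefore at most $|\delta\psi|\,\rho\,|\delta\ell|$.
\end{proof}

Let $f$ be as in Proposition \ref{P:main}(i), and set $q=\nabla f-\frac12Jz$. In $D_3$ we have $|p-q|\le3$, so that $\frac12|q|\le\rho\le2|q|$ wherever $|q|\ge6$.

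\begin{lemma}\label{L:caccI}
Let $h\ge0$ be smooth and non-decreasing, with $h=0$ on $[0,6]$. For every $\eta\in C^\infty_0(D_3)$,
\begin{equation}\label{caccI}
\int h(|q|)\,\eta^2\,\frac{|\delta q|^2}{\rho^2}\,d\mu\le16\int h(|q|)\,|\delta\eta|^2d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Since $J$ is antisymmetric, $\p_ip=\nabla q_i$. Differentiating \eqref{I} thus gives $\dv(\rho^{-1}\delta q_i)=0$. Test this equation with $q_ih(|q|)\eta^2$ and sum over $i$:
$$\int\Big(h\eta^2|\delta q|^2+|q|h'\eta^2\big|\delta|q|\big|^2+2h\eta|q|\,\delta|q|\cdot\delta\eta\Big)\frac{d\mu}{\rho^2}=0 .$$
The second term is non-negative. The conclusion follows from $\big|\delta|q|\big|\le|\delta q|$, $|q|\le2\rho$ and the Cauchy--Schwarz inequality.
\end{proof}

Fix a smooth non-decreasing $h_0$ with $h_0=0$ on $[0,6]$ and $h_0=1$ on $[7,\infty)$. Fix also a smooth function $L$ with $L=1$ on $[0,7]$, $0\le sL'(s)\le1$ for all $s$, and $sL'(s)=1$ for $s\ge8$. Put $\ell=L(|q|)$. In $D_3$ we have $\log|q|-2\le\ell\le4+\rho$. Moreover $\delta\ell=0$ where $|q|\le7$, while
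\begin{equation}\label{point}
|\delta\ell|\le2\frac{|\delta q|}{\rho},\qquad|\delta\nu|\le\frac{|\delta p|}{\rho}\le\frac{|\delta q|}{\rho}+C\qquad\text{where }|q|\ge7 .
\end{equation}
With $h=h_0L^{\beta_j}$, Lemma \ref{L:caccI} gives \eqref{hyp} for the constant sequence $\ell_j=\ell$. By Lemma \ref{L:moser} and continuity,
\begin{equation}\label{supI}
\ell(0)\le C\int_{B_1}\ell\,d\mu .
\end{equation}

It remains to bound this integral. Let $\Sigma_r=\{z\in D_r:f(z)>-r\}$. The graph over $\Sigma_3$ is covered by $C(1+M)$ vertical translates of $B_3$, so \eqref{area} gives $\mu(\Sigma_3)\le C(1+M)$. Since $\nabla f=p-\frac12Jz$, we have $|\delta f|\le|z|/2$. Hence there is a cut-off $\eta$, the product of a function of $z$ and a function of $f$, which equals $1$ on $\Sigma_2$, vanishes off $\Sigma_3$, and has $|\delta\eta|\le C$. From \eqref{caccI} with $h=h_0$ and from \eqref{point} we obtain
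\begin{equation}\label{enI}
\int_{\Sigma_2}(1+|\delta\nu|)\,|\delta\ell|\,d\mu\le C(1+M).
\end{equation}

Now take $0\le\zeta\in C_0^\infty(D_2)$ with $\zeta=1$ on $D_1$. Take also a smooth non-decreasing function $\gamma$ such that
\begin{equation}\label{gamma}
\gamma=0\text{ on }(-\infty,-2],\qquad\gamma'\ge1\text{ on }[-1,1],\qquad\gamma'=0\text{ on }[2,\infty).
\end{equation}
Put $\phi=\zeta\gamma(f)$ and test \eqref{I} with $\phi\ell$. Since $\nu\cdot\nabla f\ge\rho-1$ in $D_2$, we get
$$\int_{B_1}\ell\,d\mu\le\int\ell\,\zeta\gamma'(f)\,\rho\,dz\le C\int_{\Sigma_2}\ell\,dz+\sum_i\Big|\int\phi\,\nu_i\,\p_i\ell\,dz\Big| .$$
The first term on the right is at most $C(1+M)$, because $\ell\le4+\rho$. The same bound holds for the second, by Lemma \ref{L:comm} with $\psi=\phi\nu_i$ and by \eqref{enI}. As $\rho(0)=|q(0)|$, Proposition \ref{P:main}(i) follows from \eqref{supI}. \qed

\subsection{Proof of the estimate for graphs over $\Hn$}
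We prove Proposition \ref{P:main}(ii). Let $u$ satisfy \eqref{II}. We sum over repeated indices and write
$$w=Tu,\qquad\alpha=\frac wW,\qquad b_j=p_lJ_{lj},\qquad a_{ij}=\frac{\p(p_i/W)}{\p p_j}.$$
For $\xi,\xi'\in\R^m$ set
$$\la\xi,\xi'\ra=Wa_{ij}\xi_i\xi'_j=\xi\cdot\xi'-\frac{(p\cdot\xi)(p\cdot\xi')}{W^2},\qquad\|\xi\|^2=\la\xi,\xi\ra .$$
Then $\|X\phi\|=|\delta\phi|\ge|X\phi|/W$. Since $b\cdot p=0$, we also have $\la b,\xi\ra=b\cdot\xi$ and $\|b\|=|b|\le W$.

\begin{lemma}\label{L:boch}
One has $X_i(a_{ij}X_jw)=0$ and
\begin{equation}\label{boch}
WX_i(a_{ij}WX_jW)\ge\Big\|XW+\frac{w}{W}\,b\Big\|^2-2\la b,Xw\ra+\frac{w^2}2 .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows by applying $T$ to \eqref{II}. Applying $X_l$ instead, and using $X_lp_j=X_jp_l+J_{lj}w$, gives
$$X_i(a_{ij}X_jp_l)+J_{lj}X_i(a_{ij}w)+J_{li}a_{ij}X_jw=0 .$$
Multiplying by $p_l$, we obtain
\begin{equation}\label{b1}
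p_lX_i(a_{ij}X_jp_l)=-\frac2W\,b\cdot Xw-w\,b_jX_ia_{ij}.
\end{equation}
Since $b\cdot p=0$ and $p_ib_jX_ip_j=p_ib_j(X_jp_i+J_{ij}w)=W\,b\cdot XW+w|b|^2$,
$$b_jX_ia_{ij}=-\frac{b\cdot XW}{W^2}-\frac{p_ib_jX_ip_j}{W^3}=-\frac{2\,b\cdot XW}{W^2}-\frac{w|b|^2}{W^3}.$$
Insert this in \eqref{b1} and use $WXW=p_lXp_l$. The result is
\begin{equation}\label{b2}
WX_i(a_{ij}WX_jW)=\sum_l\|Xp_l\|^2-2\la b,Xw\ra+\frac{2w}{W}\la b,XW\ra+\frac{w^2}{W^2}\|b\|^2 .
\end{equation}

At a given point choose an orthonormal basis $e_1,\dots,e_m$ of $\R^m$ with $p=|p|e_1$. Let $S_{il}$ be the entries of the matrix $(X_ip_l)$ in this basis. Then
$$\sum_l\|Xp_l\|^2=\sum_l\Big(W^{-2}S_{1l}^2+\sum_{i\ge2}S_{il}^2\Big).$$
The components of $XW$ are $|p|S_{i1}/W$, so the terms with $l=1$ contribute at least $\|XW\|^2$. Since $S_{il}-S_{li}=w\,e_i\cdot Je_l$, the terms with $i,l\ge2$ contribute at least
$$\frac{w^2}4\sum_{i,l\ge2}(e_i\cdot Je_l)^2=\frac{w^2}{4}\big(2n-2|Je_1|^2\big)\ge\frac{n-1}2\,w^2 .$$
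As $n\ge2$, \eqref{b2} implies \eqref{boch}.
\end{proof}

\begin{lemma}\label{L:cacc}
Let $\beta\ge0$, and let $\eta\in C_0^\infty(\Om)$ satisfy $\eta\ge0$ and $|\delta\eta|\le D$. Let $\lambda>0$ satisfy $5(1+\beta)\lambda D\le1$. Put
$$F=\sqrt{W^2+\lambda^2\eta^2w^2},\qquad\ell=1+\log F .$$
Then
\begin{equation}\label{caccII}
\int\ell^\beta\eta^2\big(|\delta\ell|^2+\alpha^2\big)\,d\mu\le\frac{12}{\lambda^2}\int_{\{\eta>0\}}\ell^\beta d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Write $\zeta=\lambda\eta$, $v=\zeta w$, $h=\ell^\beta$, $h'=\beta\ell^{\beta-1}$ and $\phi=h\eta^2$. Note that $h'\le\beta h$. All integrals in this proof are over $\{\eta>0\}$, with respect to the measure $dx/W=d\mu/W^2$. Set
$$G_1=XW+\frac wW\,b,\qquad G_2=Xv-\frac b\zeta .$$
Multiplying \eqref{boch} by $\phi$ and integrating by parts gives
$$\int\la WXW,X\phi\ra+\phi\Big(\|G_1\|^2-2\la b,Xw\ra+\frac{w^2}2\Big)\le0 .$$
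Testing the equation for $w$ with $\zeta^2w\phi$ gives
$$\int\la vXv,X\phi\ra+\phi\big(\|Xv\|^2-w^2\|X\zeta\|^2\big)-vw\la X\zeta,X\phi\ra=0 .$$
We add these two relations and use two pointwise facts. First, since $\zeta Xw=Xv-wX\zeta$,
$$\|Xv\|^2-2\la b,Xw\ra=\|G_2\|^2-\frac{\|b\|^2}{\zeta^2}+\frac{2w}{\zeta}\la b,X\zeta\ra\ge\|G_2\|^2-\frac{2W^2}{\zeta^2}-w^2\|X\zeta\|^2 .$$
Second, the terms containing $b$ cancel in $WG_1+vG_2$, which therefore equals $FXF$. Since $F^2=W^2+v^2$, it follows that $\|G_1\|^2+\|G_2\|^2\ge\|XF\|^2$. We arrive at
$$\int\la FXF,X\phi\ra+\phi\|XF\|^2+\phi\frac{w^2}2\le\int\frac{2\phi W^2}{\zeta^2}+2\phi w^2\|X\zeta\|^2+vw\la X\zeta,X\phi\ra .$$
Now $XF=FX\ell$, $X\phi=h'\eta^2X\ell+2h\eta X\eta$, $\|X\zeta\|\le\lambda D$ and $|v|\le F$. Hence
\begin{multline*}
\int(h+h')\eta^2F^2\|X\ell\|^2+\tfrac12h\eta^2w^2\\
\le\int\frac{2hW^2}{\lambda^2}+4\lambda^2D^2h\eta^2w^2+\lambda Dh'\eta^2F|w|\,\|X\ell\|+2Dh\eta F^2\|X\ell\| .
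\end{multline*}
By Young's inequality, the last two terms are bounded respectively by
$$h'\eta^2F^2\|X\ell\|^2+\tfrac\beta4\lambda^2D^2h\eta^2w^2\quad\text{and}\quad\tfrac12h\eta^2F^2\|X\ell\|^2+2D^2h(W^2+\lambda^2\eta^2w^2).$$
The total coefficient of $h\eta^2w^2$ on the right is then $(6+\beta/4)\lambda^2D^2\le1/4$. Therefore
$$\int h\eta^2\big(\tfrac12F^2\|X\ell\|^2+\tfrac14w^2\big)\le\Big(\frac2{\lambda^2}+2D^2\Big)\int hW^2\le\frac3{\lambda^2}\int hW^2 .$$
Since $F\ge W$, this proves \eqref{caccII}.
\end{proof}

Let $u$ be as in Proposition \ref{P:main}(ii). Apply Lemma \ref{L:cacc} with $\beta=\beta_j$, with $\eta$ the restriction of $\eta_j$ to the graph, and with
$$\lambda=\lambda_j=\big(5(1+\beta_j)C_12^j\big)^{-1}.$$
The resulting functions $\ell_j$ satisfy \eqref{hyp} with $\Lambda=\Lambda(n,k)$. In $B_{r_{j+1}}$ we have $\lambda_{j+1}\eta_{j+1}\le\lambda_j=\lambda_j\eta_j$, and so $\ell_{j+1}\le\ell_j$ on that part of the graph. Moreover $\ell_j\ge1+\log W$ and $\ell_0\le1+\log W+|\alpha|$. Lemma \ref{L:moser} gives
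\begin{equation}\label{supII}
\log W(0)\le C\int_{\{x\in B_1:\,|u|<1\}}(1+\log W+|\alpha|)\,d\mu .
\end{equation}

Let $\Sigma_r=\{x\in B_r:u(x)>-r\}$. The graph over $\Sigma_3$ is covered by $C(1+M)$ translates, in the $y$ direction, of $B_4\subset\G_{k+1}$. Hence $\mu(\Sigma_3)\le C(1+M)$. Since $|\delta u|\le1$, there is a cut-off $0\le\eta\le1$ which equals $1$ on $\Sigma_2$, vanishes off $\Sigma_3$, and has $|\delta\eta|\le C$. Lemma \ref{L:cacc}, with $\beta=0$ and a constant $\lambda=\lambda(n,k)\le1$, yields a function $\ell$ such that
\begin{equation}\label{enII}
1+\log W\le\ell\le W(1+|\alpha|),\qquad\int_{\Sigma_2}\big(1+|\delta\ell|^2+\alpha^2\big)\,d\mu\le C(1+M).
\end{equation}
Test \eqref{II} with $\ell\zeta\gamma(u)$, where $\gamma$ is as in \eqref{gamma} and $0\le\zeta\in C_0^\infty(B_2)$ equals $1$ on $B_1$. Since $|p|^2/W\ge W-1$, we obtain
$$\int_{\{x\in B_1:\,|u|<1\}}\ell\,d\mu\le C\int_{\Sigma_2}(\ell+|X\ell|)\,dx\le C\int_{\Sigma_2}(1+|\alpha|+|\delta\ell|)\,d\mu .$$
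Together with \eqref{supII} and \eqref{enII}, this proves Proposition \ref{P:main}(ii). \qed

\begin{proof}[Proof of Corollary \ref{C:liou}]
Apply Theorem \ref{T:II} to $-u$ in $B_R(x)$ and let $R\to\infty$. This shows that $W$ is bounded on $\Hn$. Lemma \ref{L:cacc}, with $\beta=0$, $D=C/R$ and $\lambda=1/(5D)$, then shows that the mean of $w^2$ over $B_R$ is $O(R^{-2})$.

The equation $X_i(a_{ij}X_jw)=0$ now has bounded, uniformly positive coefficients. For such equations $\sup_{B_{R/2}}w^2$ is bounded by a constant, independent of $R$, times the mean of $w^2$ over $B_R$ (see \cite{CDG}, and \cite{CCR} for the parabolic theory). Hence $Tu=0$. Thus $u=u(z)$ is an entire Euclidean minimal graph with bounded gradient, and such a graph is affine \cite{Moser}.
\end{proof}

\subsection{Proof of the interior regularity}
We prove the two parts of Theorem \ref{T:reg} together. In both we call the minimizer $u$, and we write
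$$P^\e(v)=(\nabla v+\tfrac12Jz,\ \e)\ \text{ in case (i)},\qquad P^\e(v)=(X^\e v,\ 1)\ \text{ in case (ii)}.$$
Equations \eqref{eqI} and \eqref{eqII} are the Euler equations of $\int|P^\e(v)|$, and the functionals \eqref{areas} are the total variations of $P^0$. We need the following known existence result (cf. \cite{CHY}, \cite{CCM}), whose short proof we recall.

\begin{lemma}\label{L:dir}
Let $\e>0$, let $D$ be a Euclidean ball, and let $\varphi$ be smooth on $\p D$. Then the Euler equation has a solution $v\in C^\infty(\overline D)$ with $v=\varphi$ on $\p D$, and $\min\varphi\le v\le\max\varphi$.
\end{lemma}

\begin{proof}
Because $J$ is antisymmetric, in Euclidean coordinates both equations have the form $A_{ij}(\cdot,Dv)\p_{ij}v=0$, with $A$ smooth and positive definite. Solutions can therefore be compared with affine functions. This bounds $v$. It also bounds $Dv$ on $\p D$, since smooth data on a sphere satisfy the bounded slope condition.

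The linearized equation is solved by the components of $\nabla v-\frac12Jz$ in case (i), and by all right invariant derivatives of $v$ in case (ii). The maximum principle thus bounds $Dv$ in $D$. These bounds are uniform for the data $\sigma\varphi$, $0\le\sigma\le1$. Existence follows from the Leray--Schauder theorem in the form \cite[Theorem 13.8]{GT}, and smoothness from Schauder theory.
\end{proof}

Minimizers in $BV$ need not be unique, so we must show that the approximating solutions recover the gradient of the given one. Take concentric Euclidean balls $D\Subset D'\Subset\Om$ with $|P^0(u)|(\p D')=0$. Let $u_j$ be mollifications of $u$: Euclidean ones with an even kernel in case (i), and averages of left translates in case (ii). Then $P^0(u_j)$ is the mollification of the measure $P^0(u)$. If $\e_j>0$ tends to $0$ fast enough, then, with $P_j=P^{\e_j}$,
\begin{equation}\label{limsup}
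\limsup_j\int_{D'}|P_j(u_j)|\le|P^0(u)|(D').
\end{equation}

Let $v_j$ be the solution given by Lemma \ref{L:dir} for $\e=\e_j$ and $\varphi=u_j$, and put $v_j=u_j$ in $D'\setminus D$. The $v_j$ are uniformly bounded. By Theorems \ref{T:I} and \ref{T:II} and left translation, the $P_j(v_j)$ are uniformly bounded on compact subsets of $D$. In case (i), the translate used at the point $z_0$ is
\begin{equation}\label{transl}
z\mapsto v_j(z_0+z)-\tfrac12z_0\cdot Jz .
\end{equation}
Along a subsequence, $v_j$ converges in $L^1(D')$ to a function $v$ equal to $u$ outside $D$. By minimality and lower semicontinuity,
\begin{equation}\label{liminf}
|P^0(u)|(D')\le|P^0(v)|(D')\le\liminf_j\int_{D'}|P_j(v_j)| .
\end{equation}

Let $U_j$ and $V_j$ be the unit vectors in the directions of $P_j(u_j)$ and $P_j(v_j)$. Testing the equation for $v_j$ with $u_j-v_j$ gives $\int_DV_j\cdot P_j(u_j)=\int_D|P_j(v_j)|$. Hence, by \eqref{limsup} and \eqref{liminf},
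$$\frac12\int_D|P_j(u_j)|\,|U_j-V_j|^2=\int_D\big(|P_j(u_j)|-|P_j(v_j)|\big)\longrightarrow0 .$$
Since $P_j(v_j)$ is locally uniformly bounded, the Cauchy--Schwarz inequality yields
\begin{equation}\label{wedge}
P_j(u_j)\wedge P_j(v_j)\to0\quad\text{in }L^1_{loc}(D).
\end{equation}

In case (i), \eqref{wedge} implies $\nabla(u_j-v_j)\wedge(\nabla v_j+\frac12Jz)\to0$ in $L^1_{loc}(D)$. Identity \eqref{comm}, with $f=v_j$ and $\ell=u_j-v_j$, shows that $\nabla(u_j-v_j)\to0$ in the sense of distributions. Therefore $\nabla v_j\to Du$ in that sense, and $u$ is locally Lipschitz in $D$. To obtain \eqref{lip}, take $D=D_{3R/4}$ and $D'\Subset D_R$, and apply Theorem \ref{T:I} in $D_{R/2}$ to \eqref{transl}, for $z_0\in D_{R/4}$.

In case (ii), the functions $X_iu_j-X_iv_j$ are among the components in \eqref{wedge}. Therefore $Xu$ is locally bounded, and $u$ is a weak solution of \eqref{II}. After changing the integrand for large $|p|$, we see that $u$ locally solves an equation $\sum X_iA_i(Xu)=0$, with $A$ smooth and $DA$ bounded and uniformly positive definite. Weak solutions of such equations in $\Hn$ are smooth, by Capogna's theorem \cite{Cap1}, \cite{Cap2}. \qed

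\section{The Sobolev inequality on perimeter-minimizing boundaries}\label{S:sob}
We now prove Theorem \ref{T:sob}. By an {\it operator of type one} on $\G_k$ we mean a matrix of operators
$$v\mapsto\int\mathcal N(x^{-1}y)\,v(y)\,dy,$$
with $\mathcal N$ smooth away from $0$ and homogeneous of degree $1-N$. Such an operator $\mathcal K$ acts continuously from compactly supported distributions to distributions. It sends bounded compactly supported functions to continuous functions. For a finite measure $\om$ with total variation $\|\om\|$, and for any measurable set $A$,
\begin{equation}\label{weak}
\int_A|\mathcal K\om|\,dx\le C|A|^{1/N}\|\om\| .
\end{equation}
Indeed $\int_A|x^{-1}y|^{1-N}dx\le Cs+s^{1-N}|A|$ for every $s>0$, and one takes $s=|A|^{1/N}$.

For $\om=(\om_1,\dots,\om_m)$ define
$$\tau=X_1\om_{n+1}-X_{n+1}\om_1,\qquad R_{ij}=X_i\om_j-X_j\om_i-J_{ij}\tau,\qquad R\om=(R_{ij}).$$
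If $\om=Xv$, then $\tau=Tv$ and $R\om=0$. The next lemma is a quantitative converse.

\begin{lemma}\label{L:hom}
There are operators $\mathcal K$ and $\mathcal H$ of type one such that every compactly supported $\R^m$-valued distribution $\om$ satisfies
\begin{equation}\label{hom}
\om=X(\mathcal K\om)+\mathcal H(R\om).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $\om$ is smooth. Let $\Theta$ be the $1$-form with $\Theta(X_i)=\om_i$ and $\Theta(T)=\tau$. Then $d\Theta(X_i,X_j)=R_{ij}$. Put $S_i=d\Theta(T,X_i)=T\om_i-X_i\tau$. Since $n\ge2$, for each $i$ there is $a\le n$ such that $i\notin\{a,a'\}$, where $a'=a+n$. As $X_i$ commutes with $X_a$ and $X_{a'}$, we have (with no summation)
\begin{equation}\label{bianchi}
S_i=X_aR_{a'i}+X_{a'}R_{ia}+X_iR_{aa'} .
\end{equation}

Fix $h=(\zeta,\sigma)\ne0$ and let $y=x\Delta_\lambda h$. For any smooth $v$, the group law gives $\p_\lambda[v(y)]=(Zv)(y)$ and $X_i^{(x)}[v(y)]=(Y_iv)(y)$, where
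$$Z=\sum_j\zeta_jX_j+2\lambda\sigma T,\qquad Y_i=X_i+\lambda(J\zeta)_iT .$$
Since $\p_\lambda Y_i=(J\zeta)_iT=-[Z,Y_i]$, it follows that
$$\p_\lambda\big[\Theta(Y_i)(y)\big]=X_i^{(x)}\big[\Theta(Z)(y)\big]+d\Theta(Z,Y_i)(y).$$
Integrating over $0<\lambda<\infty$, we get
\begin{multline}\label{ray}
-\om_i(x)=X_i\int_0^\infty\big(\zeta\cdot\om+2\lambda\sigma\tau\big)(x\Delta_\lambda h)\,d\lambda\\
+\int_0^\infty\Big(\sum_j\zeta_jR_{ji}+2\lambda\sigma S_i-\lambda(J\zeta)_i\sum_j\zeta_jS_j\Big)(x\Delta_\lambda h)\,d\lambda .
\end{multline}

Multiply \eqref{ray} by a function $\varphi(h)\in C_0^\infty(\G_k\setminus\{0\})$ of integral one, and integrate in $h$. By the definition of $\tau$ and by \eqref{bianchi}, every factor $\lambda$ multiplies first horizontal derivatives of $\om$ in the first line, and of $R\om$ in the second. We have
$$\lambda(X_jv)(x\Delta_\lambda h)=X_j^{(h)}[v(x\Delta_\lambda h)],$$
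so an integration by parts in $h$ removes both the factor and the derivative. Every term then takes the form
$$\int_0^\infty\!\!\int\tilde\varphi(h)\,v(x\Delta_\lambda h)\,dh\,d\lambda=\int\mathcal N(x^{-1}y)v(y)\,dy,\qquad\mathcal N=\int_0^\infty\tilde\varphi\circ\Delta_{1/\lambda}\,\frac{d\lambda}{\lambda^N}.$$
Here $\tilde\varphi\in C_0^\infty(\G_k\setminus\{0\})$, and $v$ is a component of $\om$ in the first line and of $R\om$ in the second. The kernel $\mathcal N$ is smooth away from $0$ and homogeneous of degree $1-N$.
\end{proof}

We apply this lemma to a piece of the minimal boundary. The potential $\mathcal K\om$ jumps by one across that piece. Rounding its small values to zero gives a compactly supported function with the same jump, and hence a competitor.

\begin{prop}\label{P:iso}
There are $K\ge8$ and $C$ such that, if $E$ minimizes the perimeter in $B_K$, then for every $\chi\in C_0^\infty(B_1)$ with $0\le\chi\le1$
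\begin{equation}\label{iso}
\mu(\{\chi=1\})\le C\Big(\int\chi\,d\mu\Big)^{\frac1{N-1}}\int|\delta\chi|\,d\mu .
\end{equation}
\end{prop}

\begin{proof}
Let $\om=\chi X\one_E=\chi\nu\mu$, $g=\mathcal K\om$ and $\theta=\mathcal H(R\om)$, so that $Xg=\om-\theta$. With $I_{ij}=(\nu_jX_i\chi-\nu_iX_j\chi)\mu$ we have
$$X_i\om_j-X_j\om_i=I_{ij}+J_{ij}\,\chi\,T\one_E,\qquad\text{and so}\qquad R_{ij}=I_{ij}-J_{ij}I_{1,n+1}.$$
The distribution $T\one_E$ has cancelled. Hence $R\om$ is a measure, and
\begin{equation}\label{curl}
\|R\om\|\le C\int|\delta\chi|\,d\mu .
\end{equation}

Let $A=\{|g|>1/4\}$. By \eqref{area}, $\|\om\|\le C$, and so $|g(x)|\le C(|x|-1)^{1-N}$ for $|x|>1$. We fix $K\ge8$ so large that this forces $A\subset B_{K-1}$. Inequality \eqref{weak} gives $|A|\le C|A|^{1/N}\|\om\|$, that is, $|A|^{1/N}\le C\|\om\|^{1/(N-1)}$. Using \eqref{weak} again, together with \eqref{curl}, we find
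\begin{equation}\label{theta}
\int_A|\theta|\,dx\le C\Big(\int\chi\,d\mu\Big)^{\frac1{N-1}}\int|\delta\chi|\,d\mu .
\end{equation}

Next we identify the jump of $g$. Since $R(X(\chi\one_E))=0$, formula \eqref{hom} shows that $\mathcal K(X(\chi\one_E))-\chi\one_E$ has zero horizontal gradient, and is therefore constant. As $\om=X(\chi\one_E)-\one_EX\chi$, we obtain
$$g=\chi\one_E+g_0,\qquad g_0=\text{const}-\mathcal K(\one_EX\chi).$$
Thus $g_0$ is continuous, and $Xg_0=-\one_EX\chi-\theta\in L^1_{loc}$.

Choose a smooth non-decreasing $\Phi:\R\to\R$ such that
$$\Phi=0\text{ on }[-\tfrac14,\tfrac14],\qquad\Phi(s+1)=\Phi(s)+1 .$$
Put $\psi=\Phi(\chi+g_0)-\Phi(g_0)$. This function is continuous, and $X\psi\in L^1$. It satisfies $0\le\psi\le1$, with $\psi=1$ where $\chi=1$ and $\psi=0$ where $\chi=0$. Moreover
$$\Phi(g)=\Phi(g_0)+\psi\one_E .$$
The product rule applies to $\psi\one_E$, as one sees by mollifying $\psi$. With the chain rule it gives
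$$X\Phi(g)=\psi\nu\mu+\one_EX\psi+\Phi'(g_0)Xg_0=\psi\nu\mu-\Phi'(g)\theta ,$$
where the last equality is checked separately on $E$ and on its complement.

Both $\Phi(g)$ and $\Phi'(g)$ vanish off $A$. We may therefore take $v=\one_E-\Phi(g)$ and $U'=B_{K-1/2}$ in \eqref{min}. Since $Xv=(1-\psi)\nu\mu+\Phi'(g)\theta$, the result is
$$\mu(\{\chi=1\})\le\int\psi\,d\mu\le\int\Phi'(g)|\theta|\,dx\le C\int_A|\theta|\,dx .$$
In view of \eqref{theta}, this proves \eqref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sob}]
By scaling and approximation we may assume that $r=1$ and that $\phi$ is smooth. Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $j\in\mathbb Z$ let
$$m_j=\mu(\{|\phi|\ge2^j\}),\qquad e_j=\int_{\{2^j<|\phi|<2^{j+1}\}}|\delta\phi|\,d\mu .$$
Inequality \eqref{iso} with $\chi=\zeta(2^{-j}|\phi|)$ gives $m_{j+1}\le C2^{-j}m_j^{1/(N-1)}e_j$. Put $s=\frac{N-1}{N-2}$, so that $s-1=\frac s{N-1}$. The sum $S=\sum_j2^{js}m_j$ is finite and comparable to $\int|\phi|^sd\mu$, and
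$$S=2^s\sum_j2^{js}m_{j+1}\le C\sum_j\big(2^{js}m_j\big)^{\frac1{N-1}}e_j\le CS^{\frac1{N-1}}\int|\delta\phi|\,d\mu .$$
This is \eqref{sob}.
\end{proof}

\end{document}
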